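# Metastability for the degenerate Potts model in infinite volume: Avrami's law and the Johnson–Mehl tessellation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the ferromagnetic $q$-state Potts model on $\mathbb Z^2$ under heat-bath Glauber dynamics, in the limit $q\to\infty$. The system is quenched from infinite temperature to a fixed generic fraction, between $3/4$ and $1$, of its transition temperature. The disordered phase is then metastable and there are $q$ stable phases. We prove that its decay is described by the Kolmogorov–Johnson–Mehl–Avrami model, with explicit nucleation rate and growth speed. We identify the relaxation time, including its prefactor, and its limit law, which is not exponential. We show that the fraction of ordered bonds converges to $1-e^{-4t^3/3}$. Furthermore, the partition of the plane according to the stable phase that arrives first converges to a Johnson–Mehl tessellation.

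## 1 Introduction

A system taken slightly past a first-order phase transition can remain for a long time in the phase that has lost its stability. The theory of this phenomenon, called *metastability*, asks when the system leaves that phase, which critical configurations it crosses, and what its typical trajectories look like. In a fixed finite volume the transition is made by one droplet, after an asymptotically exponential waiting time. In a large sample many droplets form, possibly of different stable phases. The standard description of this situation is the model of Kolmogorov, Johnson and Mehl, and Avrami (KJMA) [18, 15, 2]. It postulates that nuclei appear as a Poisson process in space and time, grow at constant speed, and stop where they meet. In the plane it predicts a transformed fraction $1-\exp(-\mathrm{const}\cdot t^3)$, and a division of space among the nuclei called the Johnson–Mehl tessellation.

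Bet, Gallo and Nardi [5] answered the three questions on a fixed torus for a Potts model with one metastable and many stable states, the former being penalized by a negative external field. In this paper we study the decay of a metastable phase into many stable phases on the whole of $\mathbb Z^2$. We do so for the Potts model without field, cooled below its first-order transition, as $q\to\infty$. The metastable phase is the disordered one. A droplet of any single spin value has exactly the energy landscape of [5], with the supercooling in the role of the field.

Our main results show that KJMA is the scaling limit of this decay. The nucleation rate is the one that [5] gives in finite volume, and the growth speed is that of polynuclear growth. We know of no earlier derivation of the KJMA law for a nearest-neighbor spin system. Degeneracy is essential to the proof, because it ensures that droplets which meet have different spins.

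The approach is as follows. The dynamics is not attractive, so we compare the sites of each spin value with an Ising process from above and, away from a sparse set of obstacles, from below. We then prove that nucleation is asymptotically Poisson, and we determine the growth speed through the longest increasing subsequence problem. This gives the arrival times of the stable phases. Finally, an entropy production argument shows that ordered regions do not melt again.

**Literature on the Potts model.** The planar model has a transition at a known temperature [3], and the transition is of first order for $q>4$ [13]. Its low-temperature dynamics in a fixed volume is studied without field in [22], with a field in [5, 6], and with general interactions in [4]. Growing tori without field are considered in [17], and mixing at the transition point in [14]. The supercooled disordered phase at large $q$ is studied non-rigorously in [21, 11].

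**Literature on metastability.** For the Ising model in a fixed volume, the critical droplet was found in [23] and the prefactor in [9]. The first nucleation time in large volumes is computed in [8]. On $\mathbb Z^2$, Dehghanpour and Schonmann [12] found the exponential order of the relaxation time, and Cerf and Manzo [10] extended this to all dimensions. The regime of fixed temperature and vanishing field is treated in [25]. These infinite-volume results use attractivity and determine only the leading order of the logarithm of the relaxation time. For a simplified irreversible model, which goes back to [16], Bollobás et al. [7] found the relaxation time up to a constant factor in the regime closest to ours. There, droplets that meet fill their bounding rectangle, which changes the KJMA time scale by a logarithmic factor. We borrow the closure operation from [1], the backward tracing of growth from [16], and space-time clusters from [12, 10].

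**Outline.** Section 2 defines the model and Section 3 states the results. Section 4 analyzes the energy landscape of one spin value. Sections 5 and 6 treat nucleation and growth. Section 7 proves the main results.

## 2 Model description

A configuration is an element $\sigma\in\{1,\dots,q\}^{\mathbb Z^2}$, with formal energy
$$H(\sigma)=-2\sum_{\{x,y\}:\,x\sim y}\mathbf 1_{\{\sigma(x)=\sigma(y)\}}.$$
The coupling $2$ is chosen so that our formulas match those of [5]. The transition point $\beta_c$ is given by $e^{2\beta_c}=1+\sqrt q$. We call a nearest-neighbor bond *ordered* if its two spins agree.

Let $w:=e^{2\beta}$, and let $n_c(x)$ be the number of neighbors of $x$ with spin $c$. Each site has an independent Poisson clock of rate one. When the clock at $x$ rings, $x$ takes spin $c$ with probability
$$\frac{w^{n_c(x)}}{\sum_{c'}w^{n_{c'}(x)}}.\tag{2.1}$$
This dynamics $(\sigma_t)_{t\ge0}$ is reversible for the Gibbs measures at inverse temperature $\beta$. The initial spins are independent and uniform. We write $S^c_t:=\{x:\sigma_t(x)=c\}$.

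## 3 Main results on the $q$-state Potts model in infinite volume

**Assumption 3.1.** We fix $h$ such that (i) $0<h<1$ and (ii) $2/h$ is not an integer. We define $\beta$ by $q-1=e^{\beta(4-h)}$, and we let $q\to\infty$.

Thus the ratio of the temperature to the transition temperature tends to $1-h/4$. In a disordered background, giving one spin to all sites of a finite set $A$ gains $2\beta$ per internal bond and loses $\log(q-1)$ per site. The net cost is $\beta\mathcal H(A)$, where
$$\mathcal H(A):=|\partial A|-h|A|$$
and $|\partial A|$ is the perimeter. This is the droplet energy of [5]. Define
$$\ell^*:=\lceil 2/h\rceil,\qquad k^*:=\ell^*(\ell^*-1)+1,\qquad \Gamma:=4\ell^*-hk^*,\qquad \varepsilon:=e^{-\beta(2-h)}=\frac w{q-1}.$$
The *nucleation rate* and the *growth speed* are
$$\lambda:=\tfrac43(2\ell^*-1)(q-1)e^{-\beta\Gamma},\qquad v:=\sqrt{4\varepsilon/3}.$$
The time and length scales are
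$$T:=(\lambda v^2)^{-1/3}=\Big(\frac{9}{16(2\ell^*-1)}\Big)^{1/3}e^{\beta(\Gamma-2)/3},\qquad L:=vT,$$
so that $\lambda L^2T=1$.

### 3.1 Transition times and grains

We call an $\ell^*\times\ell^*$ square of sites a *supercritical square*. For $x\in\mathbb R^2$, let $\tau_x$ be the first time at which the site $\lfloor Lx\rfloor$ belongs to a monochromatic supercritical square. Let $s_x$ be its spin at that time.

Let $\Pi$ be a Poisson process of unit intensity on $\mathbb R^2\times[0,\infty)$, and let $\|\cdot\|$ be the supremum norm. Set
$$\theta(x):=\min_{(z,u)\in\Pi}\big(u+\|x-z\|\big),$$
and let $\iota(x)$ be the minimizing point, which is almost surely unique for each $x$. The level sets of $\iota$ form the Johnson–Mehl tessellation for this norm.

**Theorem 3.1** (Johnson–Mehl limit). *Under Assumption 3.1, for any $x_1,\dots,x_k\in\mathbb R^2$,*
$$\Big(\big(\tau_{x_i}/T\big)_i,\ \big(\mathbf 1_{\{s_{x_i}=s_{x_j}\}}\big)_{i,j}\Big)\ \xrightarrow{d}\ \Big(\big(\theta(x_i)\big)_i,\ \big(\mathbf 1_{\{\iota(x_i)=\iota(x_j)\}}\big)_{i,j}\Big).$$
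*In particular, $\mathbb P(\tau_0>tT)\to e^{-4t^3/3}$ for every $t>0$.*

### 3.2 Transformed fraction

**Theorem 3.2** (Avrami's law). *Under Assumption 3.1, for every $t>0$,*
$$\mathbb P\big(\sigma_{tT}(0)=\sigma_{tT}(e_1)\big)\to1-e^{-4t^3/3}.$$
*Moreover, with probability tending to one, the bond $\{0,e_1\}$ is ordered at time $tT$ if and only if $\tau_0\le tT$.*

**Remark 3.1.** Theorem 3.1 concerns the first stable phase to reach each point, and Theorem 3.2 shows that the point is still ordered at later times of order $T$. We do not prove that the boundaries between grains stay in place once they have formed. Nor do we treat the field-driven model of [5] on $\mathbb Z^2$ at fixed $q$. There, droplets with equal spins meet with positive probability, and in view of [7] we do not expect the KJMA law.

## 4 Energy landscape analysis

### 4.1 Conventions

We fix $\bar t>0$ and observe the process up to time $\bar tT$. A sequence of rings at successive neighboring sites, starting from a given site, covers $d\ge19t$ steps within time $t$ with probability at most $(4et/d)^d$. We refer to this as *bounded speed*. It allows us to replace $\mathbb Z^2$ by the torus $\Lambda$ of side $N:=\lceil\beta T\rceil$, and we do so.

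Distances are graph distances, and the radius of a square refers to $\|\cdot\|$. Lengths are rounded to integers. The letters $C,\kappa$ denote positive constants independent of $q$. An event holds *with high probability* (w.h.p.) if its probability tends to one. It holds *with overwhelming probability* (w.o.p.) if its complement has probability less than $e^{-C\beta}$ for every $C$ and all large $q$. There are only $e^{O(\beta)}$ choices of a spin, a box and an integer time, so a statement that holds w.o.p. holds for all these choices at once.

We call a count *sparse* if it exceeds $k$ with probability at most $C_ke^{-\kappa\beta k}$, with $\kappa$ depending only on $h$. A Poisson count with mean at most $e^{-\kappa\beta}$ is an example. We fix $K=K(h)$ so large that w.h.p. none of the $e^{O(\beta)}$ sparse counts used below exceeds $K$. We write $K_1$ for larger constants depending only on $h$.

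To *force* a bounded sequence of updates means to require that it occurs within one unit of time, with no other ring in a bounded neighborhood.

The function $4\ell-h(\ell(\ell-1)+1)$ increases for $\ell\le\ell^*$, and $\ell^*\ge3$. Hence $\Gamma\ge12-7h$, and
$$\varepsilon T\ge\kappa e^{4\beta(1-h)/3}.\tag{4.1}$$
Put $\vartheta:=1-h(\ell^*-1)/2>0$ and $t_*:=e^{\beta(h(\ell^*-2)+\vartheta)}$. Then $\varepsilon t_*=e^{-\beta\vartheta}$. Note also that $q>\varepsilon^{-2}$.

### 4.2 Comparison processes

Attach to every ring independent mean-one exponential variables $E_1,\dots,E_q$. Let the site take the spin $c$ that minimizes $E_cw^{-n_c}$, which realizes (2.1). Put $M:=\min_cE_c$. The minimizing index is uniform and independent of $M$, and the other differences $E_c-M$ are independent mean-one exponentials.

A ring is a *$c$-germ* if $E_c=M$, and a *$c$-seed* if $E_c\le wM$. Germs are seeds. An initial spin $c$ counts as a $c$-germ at time $0$.

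**Upper process.** The set $\eta^c_t$ of *occupied* sites starts from $S^c_0$. After a ring at a site with $n$ occupied neighbors, the site is occupied if and only if $E_c\le w^nM$. This has probability
$$p(n):=\frac{w^n}{w^n+q-1},\qquad\text{so that}\quad p(0)=\frac1q,\quad p(1)\sim\varepsilon,\quad 1-p(2)\sim e^{-\beta h}.$$
Thus $\eta^c$ is the monotone heat-bath dynamics for $\mathcal H$. Occupation requires a germ if $n=0$, and a seed if $n=1$. If $\sigma$ chooses $c$, then $E_cw^{-n_c}\le M$. Therefore $S^c_t\subset\eta^c_t$ for all $t$.

**Lower process.** Fix a spin $s$. A site is *flagged* if two of its neighbors share a spin other than $s$. A site with three neighbors in $S^s$ is never flagged. An unflagged site with $n$ neighbors in $S^s$ chooses $s$ with probability at least
$$\underline p(n):=\frac{w^n}{w^n+(q-1)(1+4\varepsilon)}.$$
Any site with $n\ge2$ chooses $s$ with probability at least $1/3$.

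At each ring let $\pi$ be the conditional probability of choosing $s$. Draw $U$ uniformly from $[0,\pi]$ if $s$ is chosen, and from $(\pi,1]$ otherwise. The variables $U$ are independent and uniform, and each is independent of the past and of the ring times. The lower process occupies a site if and only if $U\le\underline p(n)$. Started inside $S^s$, it stays inside $S^s$ as long as the sites it updates are unflagged. Its reversible weights are $e^{-\beta\mathcal H(A)}(1+4\varepsilon)^{-|A|}$.

Either process *in $B$* is obtained by keeping all sites outside $B$ vacant. Suppose that $B$ has fixed size and that the initial law is at most $e^{-\beta(\mathcal H-E)}$ pointwise. Domination by a multiple of the invariant measure persists in time, and all rates are bounded. Hence
$$\mathbb P(\text{the process visits }A\text{ before time }t)\le C(1+t)e^{-\beta(\mathcal H(A)-E)}.\tag{4.2}$$
The empty set and the law of $S^c_0\cap B$ both satisfy the hypothesis with $E=0$.

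### 4.3 Subcritical and supercritical sets

The *closure* of $A$ is obtained by repeatedly adding sites with at least two neighbors in the set. It is a union of rectangles at mutual distance at least $3$. Its perimeter and its energy are at most those of $A$. We say that $A$ *spans* a rectangle $R$ if $A\cap R$ has closure $R$. This is the case if $A$ contains a full row and a full column of $R$.

A set is *subcritical* if its closure contains no supercritical square. Since $h(\ell^*-1)<2$, subcritical sets have $\mathcal H\ge0$. A set that meets $a$ rows and $b$ columns has perimeter at least $2(a+b)$ and at most $ab$ sites. In particular,
$$|A|\ge k^*\ \Rightarrow\ |\partial A|\ge4\ell^*,\qquad\qquad |A|=k^*\ \Rightarrow\ \mathcal H(A)\ge\Gamma.\tag{4.3}$$

**Lemma 4.1.** *Let $B$ be a box of fixed size.*

*(a) Run the upper process in $B$ from any set, ignoring all seeds. W.o.p., within time $\beta^2e^{\beta h(\ell^*-2)}$ it becomes empty or contains a supercritical square.*

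*(b) Run the lower process in $B$ from a set containing a supercritical square. W.h.p. it fills $B$ before time $\beta^2/\varepsilon$.*

*Proof.* (a) Without seeds the closure never grows. If the set is not subcritical, we can force its closure to be filled, with probability at least $\kappa$. Otherwise some rectangle of the closure has a side of at most $\ell^*-1$ sites. We force these sites to be vacated in order, starting from a corner. Each has at most two occupied neighbors at its turn, and the last has at most one. So the forcing has probability at least $\kappa e^{-\beta h(\ell^*-2)}$. It strictly decreases the closure, which can happen at most $|B|$ times.

(b) Suppose that the process contains a rectangle $R\ne B$ with both sides at least $\ell^*$, and compare it with the process in $R$. A subset of $R$ that misses exactly $\ell^*-1$ sites meets all rows and columns of $R$. Its energy is therefore at least $\mathcal H(R)+h(\ell^*-1)$. Since $h(\ell^*-1)>2-h$, by (4.2) w.h.p. no such set is visited before time $\beta/\varepsilon$. Until then $R$ is spanned, and in each unit of time we can force $R$ and an adjacent row or column to be filled, with probability at least $\kappa\varepsilon$. So w.h.p. the rectangle grows within time $\beta/\varepsilon$. A bounded number of such steps fills $B$. $\square$

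### 4.4 The gate and the prefactor

The next lemma adapts the gate and prefactor computations of [23, 9, 5].

**Lemma 4.2.** *Start the upper process from the empty set in a square $B$ of fixed side $\rho$. The probability that it contains a supercritical square before time $\beta t_*$ is*
$$\big(1+O(1/\rho)+o(1)\big)\,\tfrac43(2\ell^*-1)\,\rho^2\beta t_*\,e^{-\beta\Gamma}.$$

*Proof.* By (4.2), paths that exceed energy $\Gamma$ are negligible. Consider any other path that reaches a supercritical square, and the last time before this at which it has $k^*-1$ sites. Its perimeter is then at most $4\ell^*-2$, so it is an $\ell^*\times(\ell^*-1)$ rectangle $R$, with $\mathcal H(R)=\Gamma-(2-h)$. The next step adds a site $x$ adjacent to $R$, which gives energy $\Gamma$. The step after that must add a neighbor of $x$ along the same side.

This side must be a long one. Otherwise the path would later have to leave an $(\ell^*+1)\times(\ell^*-1)$ rectangle while having at least $k^*$ sites. By (4.3) it would then reach energy at least $4\ell^*+2-h(\ell^*)^2>\Gamma$.

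The process is at $R$ with probability at most $e^{-\beta\mathcal H(R)}$ at any time. So the expected number of steps $R\to R\cup\{x\}$ is at most $\beta t_*e^{-\beta\Gamma}$. If $x$ is at an end of the side, the next jump adds a neighbor of $x$ with probability $1/2+o(1)$. For other $x$ this probability is $2/3+o(1)$. Summing over two orientations and two long sides gives $4(1+\frac23(\ell^*-2))=\frac43(2\ell^*-1)$ per position. This proves the upper bound.

For the lower bound, let $u\in[t_*,\beta t_*-\beta]$. Consider the probability of being at $R$ at time $u$ without having contained a supercritical square. By reversibility it equals $e^{-\beta\mathcal H(R)}$ times the probability of going from $R$ to the empty set in time $u$ under the same restriction. The latter tends to one by Lemma 4.1(a), since w.h.p. no seed falls in $B$ before time $\beta t_*$. After the two steps above, w.h.p. the row is completed within time $\beta$ with no other jump. These events are disjoint for different $(u,R,x)$, and they give the matching bound. $\square$

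## 5 Nucleation

### 5.1 Space-time clusters

Consider the occupied space-time points of $\eta^c$ up to a given time. Join two of them if they are simultaneous and at distance at most $2$, or if they lie on a time segment during which one site stays occupied. The components are called *clusters*. Each cluster evolves as it would if it were alone. It is a *droplet* if it has contained a supercritical square, and *dust* otherwise. A *nucleation* occurs when a cluster containing no earlier droplet becomes a droplet. We write $(z_c,t_c)$ for the position and time of the first nucleation of spin $c$.

A $c$-germ is *fertile* if, within distance $6$ and during the next $2\beta^2$ units of time, there is another $c$-germ or there are two other $c$-seeds.

Let $B$ be a box of side $2K$ and let $n\ge0$. Start the upper process of spin $c$ in $B$ from the empty set just before time $\max(0,(n-1)t_*)$. We let $\mathcal N(c,B,n)$ be the event that it contains a supercritical square by time $(n+1)t_*$. On this event the process either starts with more than $k^*$ sites or visits a set of $k^*$ sites. By (4.2) and (4.3),
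$$\mathbb P(\mathcal N(c,B,n))\le Ct_*e^{-\beta\Gamma}.\tag{5.1}$$

**Lemma 5.1** (Good event). *W.h.p. the following hold for all spins $c$, all positions and all times up to $\bar tT$.*

- *(G1) Each site rings at most $\beta^2$ times per unit of time. It has a ring that is not a $c$-seed in every interval of length $\beta^2$. At every ring the two smallest variables $E_{c'}$ are at most $\beta^2/q$.*
- *(G2) A box of side $\beta$ contains at most $K$ $c$-seeds in any interval of length $2t_*$.*
- *(G3) A space-time box with sides at least $1$ and volume at most $\varepsilon^{-7/4}$ contains at most $K$ fertile germs, of all spins together.*
- *(G4) The conclusion of Lemma 4.1(a) holds for every box of side $2K$, every starting set and every integer starting time.*
- *(G5) No two disjoint boxes $B,B'$ both have events $\mathcal N(c,B,n)$, $\mathcal N(c,B',n')$.*

*Proof.* Properties (G1) and (G4) hold w.o.p., and the count in (G2) is sparse.

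For (G3), condition on ring times and minima $M$ that obey the bounds in (G1). A ring is a $c$-germ with probability $1/q$, and for one $c$ only. Given its minimizing index, it is a seed for each other spin independently, with probability at most $wM\le\beta^2\varepsilon$. So a prescribed list of such requirements has probability at most the product of these bounds. Hence $k$ given spins all have a fertile germ in the box with probability at most $(\beta^C\varepsilon^{-7/4}\varepsilon^2/q)^k$. Summing over the spins shows that the number of spins with a fertile germ is sparse. The number of germs of any one spin in the box is also sparse, because $q>\varepsilon^{-2}$.

For (G5), events in disjoint boxes are independent. By (5.1), the expected number of pairs is at most
$$Cq\,(N^2Te^{-\beta\Gamma})^2\le Cq\beta^4(qv^2)^{-2}\le C\beta^4e^{-\beta h}.\qquad\square$$

We work on the good event from now on. To *disable* a germ means to treat it as an ordinary seed, so that it cannot occupy a site without occupied neighbors.

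**Lemma 5.2** (Dust). *The following hold for $\eta^c$, and for any process obtained from it by disabling germs.*

*(a) A dust cluster fits in a box of side $2K$ and has age at most $t_*$. The same is true of a cluster at its nucleation. Hence a nucleation implies an event $\mathcal N(c,B,n)$ with $B$ containing the cluster.*

*(b) A cluster that has contained two simultaneous sites at distance exactly $2$ contains a fertile germ. This also holds for the upper process started from the empty set in a box.*

*Proof.* (a) Consider the first time at which one of the two bounds is about to fail. If it is the bound on the size, the cluster still fits in a box of side $4K+5$ just afterwards. By (G2) it contains at most $K$ seeds. Its spatial projection lies in the closure of their positions, and by connectedness in one rectangle of that closure. This rectangle has perimeter at most $4K$, a contradiction.

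If it is the bound on the age, then by (G2) the lifetime contains an interval of length $t_*/(2K+2)$ that starts at an integer time and has no seed in the box. By (G4) the cluster dies or contains a supercritical square during this interval, again a contradiction. The last assertion follows by monotonicity.

(b) Up to the first time with such a pair, no site has two occupied neighbors. So the last ring of every occupied site is a seed, and by (G1) it occurred within the last $\beta^2$ units of time. Suppose that the earliest germ $g$ of the cluster is not fertile. During the next $2\beta^2$ units of time no other part of the cluster comes within distance $5$ of $g$, since this requires two seeds. The part generated by $g$ has at most two sites, which are adjacent, and it dies within this time. It is therefore the whole cluster, a contradiction. $\square$

A site flagged for $s$ is adjacent to a droplet of another spin, or to a dust cluster with a fertile germ. So (G3) and Lemma 5.2 give the following.

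**Corollary 5.1** (Flags are rare). *Let $D$ be a box and $I$ a time interval with $|D|(|I|+t_*)\le\varepsilon^{-5/3}$. Suppose that no droplet of a spin other than $s$ comes within distance $1$ of $D$ during $I$. Then at most $K_1$ sites of $D$ are flagged during $I$, and all these flags occur within $K$ time intervals of length $t_*$.*

### 5.2 The Poisson limit

**Proposition 5.1** (Nucleation). *Fix $D>0$ and an integer $r\ge\ell^*$, and consider the window $[-DL,DL]^2\times[0,\bar tT]$. There is a random set $\mathcal P$ of triples $(z,u,c)$ with the following properties.*

*(a) The points $(z/L,u/T)$ converge in law to $\Pi$ restricted to $[-D,D]^2\times[0,\bar t]$. W.h.p. their spins $c$ are distinct.*

*(b) W.h.p., whenever $(z_c,t_c)$ lies in the window, $\mathcal P$ contains a triple $(z_c+o(L),t_c+o(T),c)$.*

*(c) W.h.p. the following holds for each $(z,u,c)\in\mathcal P$. Either a droplet of another spin comes within distance $\beta$ of $z$ before time $u+\beta^3/\varepsilon$, or by this time $S^c$ has contained an $r\times r$ square within distance $\beta$ of $z$.*

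*Proof.* Divide the window into cells $B\times I$, with $B$ a square of side $\rho$ and $|I|=\beta t_*$. We let $\rho\le\beta/10$ tend to infinity so slowly that Lemma 4.2 still applies. Let $\xi^c$ be the upper process in $B$ started from the empty set at the beginning of $I$. Let $N_c$ be the event that $\xi^c$ contains a supercritical square during $I$. When $N_c$ occurs, put $(z,u,c)$ in $\mathcal P$, where $(z,u)$ is the lower corner of the cell. Different cells are independent.

Fix a cell and a spin $c$. Condition on the ring times, on the variables $E_c$, and on the minima $M':=\min_{c'\ne c}E_{c'}$. These determine $N_c$. We may assume the bounds of (G1), whose failure is much less likely than $N_c$. Independently for different rings, a ring is a $c'$-germ with probability at most $1/(q-1)$, for each $c'\neq c$. It is a $c'$-seed with probability at most $1/(q-1)+wM'\le2\beta^2\varepsilon$. Hence, conditionally on $N_c$, the following hold w.h.p.

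1. No fertile germ of another spin lies within distance $2\beta$ and time $\beta^3/\varepsilon$ of the cell. The expected number of such germs is at most $\beta^C\varepsilon^{-1}\varepsilon^2$.
2. No ring in the cell is a $c'$-seed for a spin $c'\ne c$ currently carried by a neighbor. The expected number of such rings is at most $\beta^Ct_*\varepsilon$.

By item 1 and Lemma 5.2(b), no other $N_{c'}$ occurs in the cell. With Lemma 4.2, the cell therefore contributes a point with probability $(1+o(1))\lambda|B||I|$. Cells are small on the scales $L$ and $T$ by (4.1), and $\lambda L^2T=1$. The spins in different cells are independent and uniform. This proves (a).

A nucleation whose cluster lies inside one cell implies $N_c$ for that cell. By Lemma 5.2(a) and (5.1), the expected number of the other first nucleations in the window is $O(1/\rho+1/\beta)$. This proves (b).

For (c), suppose that no droplet of another spin comes near. By item 1 there are no flags near the cell. If $\xi^c\subset S^c$ and $\xi^c$ occupies a site at a ring, then $E_cw^{-n_c}\le M$. The site can then choose $c'\ne c$ only if $n_{c'}=1$ and the ring is a $c'$-seed, which item 2 excludes. So $\xi^c\subset S^c$ throughout $I$. At the stopping time when $\xi^c$ first contains a supercritical square, we apply Lemma 4.1(b) to the lower process in an $r\times r$ box around it. The expected number of points of $\mathcal P$ is bounded, so (c) follows. $\square$

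## 6 Growth of supercritical droplets

### 6.1 Chains of seeds

Fix a small $\delta'>0$. W.o.p., from any starting time, the time needed to see rings at $d$ consecutive sites of a row, one after another, lies in
$$\big[(1-\delta')d-\beta^2,\ (1+\delta')d+\beta^2\big].\tag{6.1}$$

We use two settings. In the *upper setting*, seeds are the $c$-seeds. In the *lower setting*, a seed is a ring with $U\le\underline p(1)$, an *error* is a ring with $U>\underline p(2)$, and a *deep error* is a ring with $U>\underline p(3)$. Errors and deep errors have rates of order $e^{-\beta h}$ and $\varepsilon e^{-2\beta h}$.

A seed at $x$ is *successful* if the next non-seed ring among $x$ and its two horizontal neighbors occurs at a neighbor, within time $\beta^2$. Otherwise it has *failed*. In the lower setting, success also requires that its row has no error within distance $\beta^3$ during the next $\beta^3$ units of time. In both settings the success probability tends to $2/3$.

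An *$(\alpha,a)$-chain* is a sequence of successful seeds $(x_k,s_k)$, one in each of a run of consecutive rows $k$, such that
$$|x_{k+1}-x_k|\le\alpha(s_{k+1}-s_k)+a.\tag{6.2}$$

**Lemma 6.1.** *Fix $\alpha\in[1/2,2]$ and $\delta>0$, and let $|a|\le\beta^C$. W.o.p. the following hold.*

*(a) Every $(\alpha,a)$-chain of length $n\le\beta^3$ within a time interval of length $D$ has $n\le(1+\delta)\sqrt\alpha\,vD+\delta\beta^2$.*

*(b) Let $D=(1+\delta)\beta^2/(\sqrt\alpha\,v)$. For every $(x,s)$ and every run of $\beta^2$ rows, there is an $(\alpha,a)$-chain in these rows. It still satisfies (6.2) when $(x,s)$ is placed before it and $(x,s+D)$ after it.*

*Proof.* We use one known result. Let $\mathsf L_n$ be the length of the longest increasing sequence in a Poisson process with mean $n$ points on a square. Then $\mathbb E\,\mathsf L_n\sim2\sqrt n$ [19, 27]. By concentration [26], $\mathbb P(|\mathsf L_n-2\sqrt n|>\delta\sqrt n)\le e^{-\kappa\sqrt n}$ for every $\delta>0$ and large $n$.

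First let each row $k$ carry an independent Poisson process of intensity $I$ on $\mathbb R^2$, and let $a=0$. Let $\mathsf h(x,s)$ be the maximal length of a chain from a fixed point to $(x,s)$ that uses rows $1,2,\dots$ in order. Select a point of row $k$ if $\mathsf h=k-1$ just before it. The selection is predictable, so the selected points form a Poisson process of intensity $I$ in the forward cone of the fixed point. The function $\mathsf h$ is the length of the longest chain of selected points. This is the usual description of polynuclear growth [24]. For two points at the same position and a time $D$ apart, the available region is a square in light-cone coordinates, of area $\alpha D^2/2$. Any other pair with this time separation gives a smaller area. So $\mathsf h$ concentrates at $D\sqrt{2I\alpha}$, which equals $\sqrt\alpha\,vD$ for $I=2\varepsilon/3$. When $vD\ge\kappa\beta^2$, the concentration holds w.o.p.

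Now condition on the non-seed rings, and cut time at each site into intervals of length $\beta^7$. Success has a range of dependence $O(\beta^3)$. So w.o.p. the fraction of each interval in which a seed would be successful is arbitrarily close to $2/3$. The successful seeds can therefore be coupled between two Poisson processes with intensities arbitrarily close to $2\varepsilon/3$, up to displacements of at most $\beta^7$. These displacements and the term $a$ are absorbed by shifting time in row $k$ by $\pm k\beta^{C}$. The total shift is $o(1/v)$. A union bound over starting rows and over a grid of endpoints completes the proof. $\square$

### 6.2 Upper bound

**Proposition 6.1.** *Fix $\delta>0$. W.h.p., for every spin $c$ and all $t\in[t_c,\bar tT]$, the droplets of $\eta^c$ lie in the square with center $z_c$ and radius $(1+\delta)v(t-t_c)+\delta L$.*

*Proof.* By (G5) and Lemma 5.2, all nucleations of spin $c$ occur at bounded distance from $z_c$. Let $t_1:=\beta^2/v$, which is $o(L)$ by (4.1). Start from the square of radius $\delta L/2$ at the last multiple of $t_1$ before $t_c$. It suffices to show that in each interval $[t,t+t_1]$ each side advances by at most $(1+\delta)\beta^2$.

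Consider the top side, and call its row $0$. Put $k_0:=\lfloor(1+\delta)\beta^2\rfloor-1$. Clusters are connected at range $2$. So it suffices to show, for each column $x_0$ along the enlarged side, that no droplet contains $(x_0,k_0)$ or $(x_0,k_0+1)$ during the interval.

**Step 1: localization.** Let $V$ be the square of radius $20t_1$ around $(x_0,0)$, and let $V^+$ be its part in rows $k\ge1$. Let $\eta'$ be the process in $V$ started from $\eta^c_t\cap V$. By bounded speed, $\eta'=\eta^c$ within distance $t_1$ of $(x_0,0)$ during the interval.

Let $\hat\eta$ be obtained from $\eta^c$ by disabling all germs except two kinds: those of the dust clusters that meet $V^+$ at time $t$, and those that occur in $V^+$ after time $t$. Since $V$ is far from $z_c$, all clusters of $\hat\eta$ are dust.

Consider rows $1,\dots,3\beta^2$ of $V$. Call one of them *bad* in either of two cases:

- it is within distance $2K+3$ of a $c$-germ that occurs during $[t-t_*,t+t_1]$;
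- during $[t,t+t_1]$ it contains a seed that has another seed within distance $2$ and time $\beta^2$.

The expected numbers of such germs and pairs are at most $\beta^C\varepsilon^{1/2}$. So the germs and the disjoint pairs are sparse, and by (G2) at most $K_1$ rows are bad. Call the other rows *good*. W.o.p. all these rows together contain at most $\beta^7$ seeds during the interval.

The process $\hat\eta$ never meets a good row. While a good row of $\eta'$ has remained empty, the part of $\eta'$ above it is contained in $\hat\eta$. Hence the first times $u_k$ at which $\eta'$ meets the good rows $k$ increase with $k$.

**Step 2: extracting a chain.** Suppose that rows $k_1,\dots,k_2$ are all good and that $u_{k_2}\le t+t_1$. We claim that rows $k_1+1,\dots,k_2-1$ contain an $(\alpha,\beta^{11})$-chain within $[u_{k_1},u_{k_2}]$, where $\alpha=1/(1-\delta')$.

Work in these rows, before time $u_{k_2}$. Call an occupied site *firm* if its last ring was not a failed seed. A failed seed is followed by a ring at its own site within time $\beta^2$, before either horizontal neighbor rings. So whenever a site rings, its occupied horizontal neighbors are firm. Moreover, whenever a seed occurs, all its occupied neighbors are firm.

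For $k_1<k<k_2$, let $\phi_k(x)$ be the first time at which column $x$ has a firm site in one of the rows $k,\dots,k_2-1$. Consider the ring at that time.

- If the site has an occupied horizontal neighbor, then an adjacent column has a smaller value of $\phi_k$.
- If it has none and the ring is not a seed, then the site above it is occupied by a failed seed. That seed had a firm neighbor, which must lie in an adjacent column. Again an adjacent column has a smaller value of $\phi_k$.
- Otherwise the ring is a successful seed, and it is not a germ. Its firm neighbor must be $(x,k-1)$. So the seed is in row $k$, and $\phi_{k-1}(x)<\phi_k(x)$ if $k>k_1+1$.

Every local minimum of $\phi_k$ is therefore of the third kind. The first occupied site of row $k_2$ is a seed lying on a firm site. From its column, follow decreasing values of $\phi_{k_2-1}$ to a local minimum $x_{k_2-1}$. From there follow $\phi_{k_2-2}$, and so on. This gives successful seeds $(x_k,s_k)$, with $s_k=\phi_k(x_k)$.

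Take a column $x$ strictly between $x_k$ and $x_{k+1}$ that contains no seed. At time $\phi_k(x)$ the ringing site needs two occupied neighbors. They can only be its neighbor on the side of $x_k$ and a neighbor below it in row $k-1$. So this ring is in row $k$. All but at most $\beta^7$ of the intermediate columns thus ring in row $k$, in order, between $s_k$ and $s_{k+1}$. Applying (6.1) to each stretch of such columns gives $s_{k+1}-s_k\ge(1-\delta')|x_{k+1}-x_k|-\beta^{10}$. The claim follows.

**Step 3: conclusion.** Choose a good row $k_*\in[k_0-2K-5-K_1,\,k_0-2K-5]$. Suppose that $u_{k_*}\le t+t_1$. The good rows up to $k_*$ form at most $K_1+1$ runs, which are crossed during disjoint time intervals. By Lemma 6.1(a), with $\delta'$ in place of $\delta$,
$$k_*\le(1+\delta')\sqrt\alpha\,\beta^2+(K_1+1)(\delta'\beta^2+2)+K_1.$$
This is false if $\delta'$ is small enough. So row $k_*$ of $\eta'$ stays empty, and $\eta^c=\hat\eta$ within distance $2K+3$ of the two sites under consideration. Any cluster through these sites is therefore a cluster of $\hat\eta$, and is dust. $\square$

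### 6.3 Lower bound

Fix a spin $s$ and use the lower setting. Throughout this subsection we assume that no droplet of another spin comes within distance $2$ of the region considered, during the time considered. W.h.p. the statements hold for all spins, positions and times at once.

Put $m:=2\beta^2$ and $W:=\lceil10\beta^2/v\rceil$. By sparsity, a space-time box with sides $10\beta^3$ contains at most $K$ errors. With Corollary 5.1, at most $K_1$ sites of a box of side $\beta$ are flagged or have an error during an interval of length $m$. Fix $r\ge\max(20K_1,\ell^*)$.

A *block* is an $r\times r$ square. It is *held* at time $t$ if it was contained in $S^s$ at some time in $[t-m,t]$. A rectangle is held if all its blocks are.

**Lemma 6.2.**

*(a) A held block stays held, and it is spanned by $S^s$ at all times.*

*(b) If $Q+e$ and $Q+e'$ are held blocks, for perpendicular unit vectors $e,e'$, then $Q$ is held after a further time $m$.*

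*(c) A held rectangle with a side of length $\ell\le W$ extends to a held rectangle with one more row along this side, within time $\beta^2/(\varepsilon\ell)+m(\ell+1)$.*

*(d) If a block is held at time $t$ and has no deep error during $[t-m,t]$, then a middle site of its top row has spin $s$ at time $t$.*

*Proof.* A spanned square of side $r$ or $r+1$ can be filled by forcing rings with $U\le1/3$, regardless of flags. So w.o.p. a square that is spanned throughout an interval of length $\beta^2$ is full at some time in that interval.

(a) Suppose that $Q\subset S^s_t$. Remove from $Q$ the sites that are flagged or have an error during $[t,t+m]$. Then repeatedly remove sites with at most one remaining neighbor. The remaining set keeps spin $s$ throughout $[t,t+m]$.

Removals of the first kind raise the perimeter by at most $4K_1$ in total. Each removal of the second kind lowers it by at least $2$. The perimeter stays at least $4r$ while fewer than $r$ sites have been removed. So at most $3K_1$ sites are removed, and the rest spans $Q$. Hence $Q$ is full again at some time in $[t+\beta^2,t+m]$.

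(b) The two blocks span a square of side $r+1$ that contains $Q$.

(c) Choose at least $\kappa\ell$ well separated blocks along the side. Each is spanned, and some site just outside it is unflagged. We can force the block to be filled, then a seed at that site, and then the rest of the new row above the block. This has probability at least $\kappa\varepsilon$, independently for the different blocks, and it creates no flags. So w.o.p. one block shifted outward becomes full within time $\beta^2/(\varepsilon\ell)$. Part (b) then completes the row.

(d) Suppose not. When this site last lost spin $s$, it had at most two neighbors in $S^s$, since there was no deep error. So it had a neighbor in the block whose spin was not $s$. Repeat the argument with that neighbor, going backward in time. Since the block was last full, at most $3K_1$ of its sites have lost spin $s$, so the resulting path never reaches the other three sides. It can therefore be continued forever, although there are only finitely many rings. $\square$

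**Proposition 6.2.** *Fix $\rho,\delta>0$.*

*(a) A block held at time $t$ is at the center of a held square of side $W$ by time $t+\beta^7/\varepsilon$.*

*(b) If a square of side $W$ is held at time $t$, then the concentric square of radius $\rho L+W$ is held at time $t+(1+\delta)\rho T$.*

*Proof.* Part (a) follows by summing Lemma 6.2(c) over $\ell\le W$. For (b), we first grow a rectangle of width $W$ upward. Let it occupy the columns $|x|\le W/2$, and call its top row $0$. By Lemma 6.2(c), any one row can be added in time at most $\beta^5/v$.

**Step 1: clean rows.** Let $n\le\beta^{10}$ be a multiple of $\beta^2$. Suppose that rows $-r,\dots,n$ of these columns have no flag and no deep error, from time $t-m$ until the end of this step. We claim that the $n$ rows are added within time $(1+C\delta')n/v+\beta^5/v$.

By Lemma 6.2(d), row $0$ has spin $s$ at all times on $|x|\le W/3$. Put $\alpha:=1-3\delta'$. Concatenating the chains of Lemma 6.1(b) along $x=0$, we get an $(\alpha,-\beta^4)$-chain $(x_k,s_k)_{k\le n}$. It satisfies $|x_k|\le W/10$ and $t\le s_k\le t+(1+C\delta')n/v$. We show by induction that row $k$ has spin $s$ on the space-time set
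$$\mathcal C_k:=\{(x,u):\ |x-x_k|\le\alpha(u-s_k)-3\beta^3,\ \ |x|\le W/3-k\beta^4\}.$$

By (6.2) and the induction hypothesis, for $u\ge s_k$ row $k-1$ has spin $s$ on the interval
$$I_u:=\{x:\ |x-x_k|\le\alpha(u-s_k)+\beta^4/2,\ \ |x|\le W/3-(k-1)\beta^4\}.$$
The seed at $(x_k,s_k)$ is successful. So it creates two adjacent sites of spin $s$, and no error occurs nearby for a time $\beta^3$. By (6.1), row $k$ has spin $s$ on $|x-x_k|\le\beta^2$ at time $s_k+\beta^3$.

Now follow an interval of spins $s$ in row $k$ over successive periods of length $\beta^3$, keeping it inside the set $I_u$ of the beginning of the period. Its interior sites have three neighbors in $S^s$, and they keep their spin. An endpoint advances at each non-error ring of the next site, and retreats only at an error at its own site. We stop it once it has advanced by $\beta^3$, so it meets at most $K$ errors in a period. Thus it retreats by at most $K$ during the period. By (6.1), it either gains at least $\alpha\beta^3$ or ends within $K$ of the boundary of $I_u$. This proves the statement for $\mathcal C_k$.

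At time $s_n+W$ all $n$ rows have spin $s$ on $|x|\le W/4$. All the blocks in these columns are then spanned and become held. Lemma 6.2(b) restores the full width in time $m(W+n)$. The claim follows.

**Step 2: arbitrary rows.** Consider the next $\beta^{10}$ rows, the $r+1$ rows below them, and the time interval $[t-m,t+2\beta^{10}/v]$. Corollary 5.1 applies to this space-time box. The number of deep errors in it is sparse, because its volume is at most $\beta^C/\varepsilon$. So boundedly many rows contain a flag or a deep error.

Apply Step 1 to the runs of rows that are at distance more than $r$ from these. Add the remaining $O(\beta^2)$ rows one at a time. The total time is at most
$$(1+C\delta')\beta^{10}/v+O(\beta^7/v).$$
Repeating this stage, the rectangle advances by $\rho L+W$ within time $(1+C\delta'+o(1))\rho T$.

**Step 3: corners.** The same holds in the other three directions, which gives a held cross. Lemma 6.2(b) fills its four quadrants, one diagonal at a time, in time $O(mL)=o(T)$. Choosing $\delta'$ small completes the proof. $\square$

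## 7 Proof of the main results

### 7.1 Transition times and grains

*Proof of Theorem 3.1.* Apply Proposition 5.1 with $D=\bar t+\max_i\|x_i\|$. Fix $x\in\{x_1,\dots,x_k\}$ and $g\in(0,1)$. Let $(z,u,s)\in\mathcal P$ minimize $u/T+\|x-z/L\|$, and put $\hat\theta(y):=u/T+\|y-z/L\|$.

Consider the event that $\hat\theta(x)<\bar t-1$ and that every other point of $\mathcal P$ gives a value at least $\hat\theta(x)+g$. By Proposition 5.1(a), its limiting probability is arbitrarily close to one if $\bar t$ is large and $g$ is small. We work on this event.

For each spin $c$, put $\theta_c(y):=t_c/T+\|y-z_c/L\|$, with the value $+\infty$ if $t_c>\bar tT$. First nucleations outside the window have $\theta_c(x)\ge\bar t$. So Proposition 5.1(b) gives
$$\theta_s(x)\ge\hat\theta(x)-o(1),\qquad\theta_c(x)\ge\hat\theta(x)+g-o(1)\quad\text{for }c\ne s.$$
By Proposition 6.1, no droplet of spin $c$ reaches $Ly$ before time $(\theta_c(y)-o(1))T$. A monochromatic supercritical square is part of a droplet. Hence $\tau_x/T\ge\hat\theta(x)-o(1)$.

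Let $y$ lie on the segment from $z/L$ to $x$, and let $c\ne s$. The triangle inequality gives
$$\theta_c(y)\ge\theta_c(x)-\|x-y\|\ge\hat\theta(y)+g-o(1).$$
Therefore
$$\text{no droplet of a spin }c\neq s\text{ enters the square of radius }gL/4\text{ around }Ly\text{ before time }(\hat\theta(y)+g/2)T.\tag{7.1}$$

By Proposition 5.1(c), Proposition 6.2(a) and (4.1), a square of side $W$ near $z$ is held for the spin $s$ at time $u+o(T)$. Apply Proposition 6.2(b) repeatedly along the segment, with steps $\rho\le g/10$ and with $\delta$ small. Its hypothesis holds at each step by (7.1). So the blocks containing $\lfloor Lx\rfloor$ are held by time $(\hat\theta(x)+\rho+\delta\bar t+o(1))T$.

Since $\rho$ and $\delta$ are arbitrary, $\tau_x/T-\hat\theta(x)\to0$ in probability. By (7.1), also $s_x=s$ w.h.p. The joint convergence now follows from Proposition 5.1(a). Finally,
$$\mathbb P(\theta(0)>t)=\exp\Big(-\int_0^t(2u)^2\,du\Big)=e^{-4t^3/3}.\qquad\square$$

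### 7.2 Transformed fraction

*Proof of Theorem 3.2.* Take $\bar t>t+1$, and let $e(t)$ be the probability that the bond $\{0,e_1\}$ is ordered at time $tT$.

**Step 1: upper bound.** An ordered bond lies in a cluster of some $\eta^c$. Suppose that this cluster is dust. By Lemma 5.2 and its proof, it contains a germ that is followed by a second seed of its spin within distance $6$ and time $2\beta^2$. This germ occurred at bounded distance from the origin during the last $t_*$ units of time. The probability of this is at most $\beta^Ct_*\varepsilon=o(1)$.

If the cluster is a droplet, then $\hat\theta(0)\le t+o(1)$ by Proposition 6.1. The law of $\theta(0)$ is continuous. So the probability that the bond is ordered while $\tau_0>tT$ tends to zero. Both assertions will follow once we prove
$$\liminf e(t)\ge1-e^{-4t^3/3}.\tag{7.2}$$

**Step 2: a local ordering event.** Let $B$ be a block, with $r$ fixed and large. Let $\mathcal E_B$ be the event that there are a spin $s$, times $u<u'\le tT$, and a set $F\subset B$ with $|F|\le K_1$, such that:

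- $S^s_u\cap B$ is subcritical;
- $B\subset S^s_{u'}$;
- no site of $B\setminus F$ is flagged during $[u,u']$.

We claim that $\liminf\mathbb P(\mathcal E_B)\ge1-e^{-4t^3/3}$.

Cut time into intervals of length $t_2:=2\beta^4/\varepsilon$. From a set that is not subcritical, the lower process in $B$ fills $B$ within time $1+\beta^2/\varepsilon$ with probability at least $\kappa$. This follows by forcing and Lemma 4.1(b). Making $\beta^2$ trials, we see that w.o.p. every flag-free interval contains a time at which $S^s\cap B$ is subcritical or equal to $B$.

Take $B$ at the origin. Let $u'$ be the first time at which $B$ is monochromatic, and let $s$ be its spin. By the proof of Theorem 3.1, $u'/T\to\theta(0)$ in law, and w.h.p. no droplet of another spin comes near $B$ before $u'$. By Corollary 5.1, at most $K_1$ sites of $B$ are flagged during $[u'-(2K+3)t_2,u']$, and this period contains a flag-free interval of the partition. In that interval $B$ is not yet full, so $S^s\cap B$ is subcritical at some time. This proves the claim.

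**Step 3: the reversed event is unlikely.** Let $\nu_0$ and $\nu$ be the laws of $\sigma_0$ and $\sigma_{tT}$. Let $\mathbb Q$ be the law of the time reversal, on $[0,tT]$, of the dynamics started from $\nu$.

Under $\mathbb Q$, the event $\mathcal E_B$ requires the dynamics to go from $B\subset S^s$ to a subcritical $S^s\cap B$, with flags only in $F$. So the lower process in $B\setminus F$, started full at time $0$ or at some ring in $B$, becomes subcritical before time $tT$. Subcritical sets have nonnegative energy, while $\mathcal H(B\setminus F)\le4r-hr^2+5K_1$. Apply (4.2) and sum over $s$, $F$ and the starting ring. For large $q$ the total is at most $e^{-\beta b_r}$, where
$$b_r:=hr^2-4r-C_0$$
and $C_0$ depends only on $h$.

For disjoint blocks with prescribed spins, these lower processes use independent rings and independent variables $U$. Hence any $j$ given disjoint blocks all satisfy $\mathcal E_B$ with $\mathbb Q$-probability at most $e^{-\beta b_rj}$. Fix $n_B:=\lfloor N/r\rfloor^2$ disjoint blocks, and let $Y$ count those for which $\mathcal E_B$ occurs. Summing over the subsets of these blocks gives
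$$\mathbb E_{\mathbb Q}\,e^{\beta b_rY}\le2^{n_B}.\tag{7.3}$$

**Step 4: entropy production.** Let $\mu$ be the Gibbs measure on $\Lambda$, let $\mathbb P$ be the law of the spin path, and write $\operatorname{Ent}$ for relative entropy. By reversibility,
$$\frac{d\mathbb P}{d\mathbb Q}=\frac{(\nu_0/\mu)(\sigma_0)}{(\nu/\mu)(\sigma_{tT})}.$$
This is the standard link between entropy production and time reversal [20]. With the entropy inequality and (7.3), it gives
$$\operatorname{Ent}(\nu_0|\mu)-\operatorname{Ent}(\nu|\mu)=\operatorname{Ent}(\mathbb P|\mathbb Q)\ge n_B\big(\beta b_r\,\mathbb P(\mathcal E_B)-\log2\big).\tag{7.4}$$

We now bound the left side from above. Let $\mathsf b$ be the number of ordered bonds, and $\mathsf k$ the number of monochromatic components. A component with $n$ sites has at most $2n$ bonds, and at most $2(n-1)$ if it does not wind around $\Lambda$. At most $N$ components wind. Hence $\mathsf k\le N^2-\mathsf b/2+N$.

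A configuration is determined by its ordered bonds and one spin per component. So the Shannon entropy of $\nu$ is at most $2N^2\log2+\mathbb E_\nu[\mathsf k]\log q$, while that of $\nu_0$ is $N^2\log q$. Also $\mathbb E_\nu[\mathsf b]=2N^2e(t)$ and $2\beta-\frac12\log q\le\beta h/2$. Therefore, for large $q$,
$$\operatorname{Ent}(\nu_0|\mu)-\operatorname{Ent}(\nu|\mu)\le\big(2\beta-\tfrac12\log q\big)\mathbb E_\nu[\mathsf b]+2N^2\log2+N\log q\le N^2\big(\beta h\,e(t)+2\big).$$
Comparing with (7.4) and using Step 2, we obtain
$$\liminf e(t)\ge\frac{b_r}{hr^2}\big(1-e^{-4t^3/3}\big).$$
Letting $r\to\infty$ proves (7.2). $\square$
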